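# Edge scaling limit of trapped one-dimensional quantum gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ground states of bosons and fermions on the line, held in a slowly varying trap and interacting through a repulsive pair potential that decays faster than $r^{-2}$. We prove that, at fixed chemical potential, the rightmost particles converge to the Airy point process and their imaginary-time trajectories converge to the Airy line ensemble. The interaction need not be weak or integrable, and it affects neither the centering nor the scale. This confirms, for continuum gases, a prediction of Stéphan.

We draw three consequences. (1) The rightmost of $N$ Lieb–Liniger bosons in a harmonic trap has GUE Tracy–Widom fluctuations whenever the coupling is much larger than $N^{1/8}$. (2) The same holds for $N$ fermions with a convex repulsion, such as the dipolar one. (3) The species of a repulsive mixture merge into a single Airy process at the edge.

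The proof views the ground state as a time slice of a Gibbsian line ensemble, for which no formulas or monotone couplings are available. We control this ensemble through the fact that adding or removing one particle cannot lower the energy.

## 1. Introduction

### 1.1. Preface

The gas of bosons on a line with contact repulsion was solved by Lieb and Liniger [LL63] in 1963. Three years earlier, Girardeau [Gir60] had shown that its impenetrable limit is equivalent to free fermions. These models now describe experiments on cold atoms, where the gas sits in a trap and the Bethe ansatz no longer applies. The leading-order energy and density profile of the trapped gas are nevertheless understood, through work of Lieb–Seiringer–Yngvason [LSY04].

A finer question is how the boundary of the cloud fluctuates. For free fermions in a harmonic trap, the positions are the eigenvalues of a GUE matrix, so the rightmost one follows the law of Tracy–Widom [TW94]. Other traps were studied by Eisler [Eis13] and by Dean–Le Doussal–Majumdar–Schehr (see [DLMS19]), and universality for free fermions was proved by Deleporte–Lambert [DL21]. These works use the fact that the ground state is a Slater determinant.

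In 2019, Stéphan [Ste19] predicted that the Tracy–Widom law survives interactions, even strong ones, because the gas is dilute at its edge. He supported this with semiclassical arguments and numerics. Some decay of the interaction is needed, since the inverse-square gas is a Gaussian $\beta$-ensemble [Sut71], whose edge depends on $\beta$ [RRV11]. To our knowledge the prediction has remained unproved, even for the Lieb–Liniger gas. Edge universality for log-gases [BEY14] starts from an explicit joint density, and here none is known.

A different route to Airy statistics has been developed for stochastic growth models. The Airy line ensemble of Prähofer–Spohn [PS02] has a Brownian resampling property, found by Corwin–Hammond [CH14]. Aggarwal–Huang [AH23] showed that this property, with a parabolic profile of the top curve, characterizes it up to a shift. Aggarwal–Corwin–Hegde [ACH24] applied this to an ensemble whose curves interact at short distances and admit no monotone coupling. Their key step is to prove that the curves stay apart on the fluctuation scale, after which the interaction can be replaced by non-intersection.

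The characterization has since been applied to alternating sign matrices by Liao [Lia26], and edge fluctuations for other weights of the domain-wall six-vertex model are obtained in [AEF26]. All of these models are integrable. The ensembles closest to ours are the area-tilted non-intersecting diffusions of Ferrari–Shlosman [FS23] and Dimitrov–Serio [DS25], which are free-fermionic.

In this paper we carry out the strategy of [ACH24] for trapped gases, with no solvability assumption on the gas.

### 1.2. Sample result

Consider $M$ bosons with Hamiltonian
$$\sum_{i=1}^M\bigl(-\partial_i^2+x_i^2\bigr)+2g\sum_{i<j}\delta(x_i-x_j),$$
and let $E_M(g)$ be the ground state energy.

**Theorem 1.1** (Theorem 2.6(a), top particle at one time). *Suppose $g_N/N^{1/8}\to\infty$, and put $\mu_N=E_N(g_N)-E_{N-1}(g_N)$. Let $x_{\max}$ be the rightmost particle in the $N$-particle ground state with coupling $g_N$. Then*
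$$(2\sqrt{\mu_N})^{1/3}\bigl(x_{\max}-\sqrt{\mu_N}\bigr)$$
*converges in distribution to the GUE Tracy–Widom law.*

The bulk of this gas resembles free fermions only when $g_N\gg N^{1/2}$. The theorem also covers the strongly correlated regime $g_N\asymp N^{1/2}$, and a range of couplings in which the bulk is a weakly interacting Bose gas. Our main result, Theorem 2.4, allows general traps, general interactions and several species.

### 1.3. Proof outline

**1.3.1. Worldlines.** By the Feynman–Kac formula, the ground state is the one-time law of a stationary family of interacting Brownian paths. Near the edge the trap acts as a constant force, and subtracting a parabola from the paths removes it. Stationarity therefore supplies the parabolic profile that [AH23] requires.

**1.3.2. Tightness and separation.** We replace the exact one-point asymptotics used in [ACH24] by two variational inequalities.

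1. *Removing a particle cannot lower the energy.* This bounds the local kinetic and interaction energy, as in the Schrödinger inequality of [HH77]. A local exclusion estimate, of the kind used in [LPS15], then bounds the density and shows that close pairs are rare.
2. *Adding a particle cannot lower the energy.* This rules out empty intervals deep inside the edge, so every curve is bounded below.

Reversibility extends these fixed-time bounds to intervals of time. Every subsequential limit is then the Airy line ensemble plus an independent shift $\mathfrak c$.

**1.3.3. Identifying the shift.** The first inequality gives an upper tail bound with the exact Tracy–Widom constant, which forces $\mathfrak c\le0$. If $\mathfrak c$ could be negative, an extra worldline running between the existing ones would gain weight exponentially in time, contradicting the second inequality. Probing an edge with an extra path is also the idea behind the tangent method [CS16] and the random walk used in [AEF26].

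### Notation

Bold symbols denote tuples. Brownian motions and bridges have variance $2$ per unit time, and $\mathbb W$ is the law of Brownian motion started from Lebesgue measure. We write $u_\pm=\max(\pm u,0)$ and set $\infty\cdot0=0$. Line ensembles are random elements of $\mathcal C(\mathbb N\times\mathbb R,\mathbb R)$, with locally uniform convergence. Constants $C,c>0$ may change between lines.

### Organization of paper

Section 2 gives the models and results. Section 3 states a general convergence theorem and its ingredients, and deduces the results from them. Sections 4–8 prove the ingredients. Appendix A proves the convexity of the energy needed at fixed particle number.

## 2. Models and statements of results

### 2.1. The Airy line ensemble

The *Airy line ensemble* $\boldsymbol{\mathcal A}=(\mathcal A_1>\mathcal A_2>\cdots)$ is the stationary ensemble of continuous curves that is determinantal with the extended Airy kernel [PS02, CH14]. Its values at time $0$ form the Airy point process. The variable $\mathcal A_1(0)$ has the GUE Tracy–Widom law, and (see [BBD08])
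$$\mathbb P(\mathcal A_1(0)>K)\sim(16\pi K^{3/2})^{-1}e^{-\frac43K^{3/2}},\qquad K\to\infty.\tag{2.1}$$

**Definition 2.1.** A strictly ordered line ensemble $\boldsymbol{\mathcal L}$ has the *Brownian Gibbs property* if the following holds for all $j\le k$ and $u<v$. Given all its values outside $\{j,\dots,k\}\times(u,v)$, the curves $\mathcal L_j,\dots,\mathcal L_k$ on $[u,v]$ are independent Brownian bridges conditioned to avoid each other, $\mathcal L_{j-1}$ and $\mathcal L_{k+1}$. Here $\mathcal L_0=\infty$.

**Proposition 2.2** ([AH23, Corollary 2.11]). *Let $\boldsymbol{\mathcal L}$ have the Brownian Gibbs property. Suppose that for each $a>0$ there is $C$ with $\mathbb P(|\mathcal L_1(t)+t^2|>a|t|+C)\le a$ for all $t$. Then $\mathcal L_k(t)+t^2=\mathcal A_k(t)+\mathfrak c$ for an Airy line ensemble $\boldsymbol{\mathcal A}$ and an independent real random variable $\mathfrak c$.*

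### 2.2. Trapped gases

**2.2.1. The Hamiltonian.** A *trap* is a continuous function $U:\mathbb R\to\mathbb R$ tending to $+\infty$ at $\pm\infty$. Fix a finite set $\mathsf S$ of species. An *interaction* assigns to each unordered pair $s,s'\in\mathsf S$ a potential
$$W_{ss'}(r)=2g_{ss'}\delta(r)+w_{ss'}(|r|),$$
where $g_{ss'}\in[0,\infty]$, and $w_{ss'}:(0,\infty)\to[0,\infty]$ is Borel and tends to $0$ at infinity. For $\boldsymbol s\in\mathsf S^N$ and real $f\in H^1(\mathbb R^N)$, set
$$Q_{\boldsymbol s}(f)=\int\Bigl(|\nabla f|^2+\sum_iU(x_i)f^2+\sum_{i<j}W_{s_is_j}(x_i-x_j)f^2\Bigr)d\boldsymbol x,$$
where the delta terms are defined by traces.

On the set where it is finite, $Q_{\boldsymbol s}$ is a closed form whose domain embeds compactly in $L^2$. Let $H_{\boldsymbol s}$ be its operator and $E_{\boldsymbol s}$ its lowest eigenvalue, with $E_\varnothing=0$. Since $Q_{\boldsymbol s}(|f|)=Q_{\boldsymbol s}(f)$, there is a normalized minimizer $\psi\ge0$. We call any such $\psi$ a *ground state*. The particle positions have law $\psi^2d\boldsymbol x$.

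**2.2.2. Statistics.** Averaging $\psi$ over the permutations that preserve $\boldsymbol s$ gives another minimizer, so $E_{\boldsymbol s}$ is the ground state energy for bosonic species. If $g_{ss}=\infty$, multiplying by $\prod\operatorname{sgn}(x_i-x_j)$ over pairs of species $s$ makes that species fermionic. This changes neither the energy nor the law of the positions [Gir60].

Thus spinless fermions are one species with $g=\infty$. The Gaudin–Yang gas of spin-$\frac12$ fermions has two species, with $g_{\uparrow\uparrow}=g_{\downarrow\downarrow}=\infty$ and $g_{\uparrow\downarrow}>0$.

**2.2.3. Worldlines.** Define the action of $N$ paths by
$$A_{u,v}(\boldsymbol B)=\int_u^v\Bigl(\sum_iU(B_i)+\sum_{i<j}W_{s_is_j}(B_i-B_j)\Bigr)dt,$$
where the delta terms are local times. The Feynman–Kac formula states that
$$e^{-tH_{\boldsymbol s}}f(\boldsymbol x)=\mathbb E_{\boldsymbol x}\bigl[e^{-A_{0,t}}f(\boldsymbol B(t))\bigr].$$
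For bounded $w$ and finite $g$, see [FOT11, §6.1]. The general case follows by monotone convergence of forms [Sim78], with the semigroup set to zero on the orthogonal complement of the form domain.

**Definition 2.3.** The *worldline process* of $\psi$ is the process $\boldsymbol B$ whose law on each interval $[u,v]$ is
$$\psi(\boldsymbol B(u))\,e^{(v-u)E_{\boldsymbol s}-A_{u,v}(\boldsymbol B)}\,\psi(\boldsymbol B(v))\;d\mathbb W^{\otimes N}.\tag{2.2}$$
It is a stationary, reversible Markov process with continuous paths and one-time law $\psi^2d\boldsymbol x$. The *worldline ensemble* $\boldsymbol X$ lists its coordinates in decreasing order, $X_1(t)\ge\dots\ge X_N(t)$. We put $X_k=X_N$ for $k>N$.

### 2.3. Main results

Call an interaction *short-range repulsive* if every pair $s,s'$ satisfies:

- (i) $r^2w_{ss'}(r)\to0$ as $r\to\infty$;
- (ii) either $g_{ss'}>0$, or $w_{ss'}$ is bounded below by a positive constant near $0$.

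Fix a trap $V$ and a chemical potential $\mu>\min V$. Let $R=\max\{x:V(x)\le\mu\}$, and assume that $V'(R)$ exists and is positive. The potential $V(\varepsilon x)-\mu$ vanishes at $R/\varepsilon$ with slope $\varepsilon V'(R)$. Kinetic and potential energy balance there on the length scale
$$\ell=(\varepsilon V'(R))^{-1/3}.$$

**Theorem 2.4** (Edge universality). *Fix $V,\mu$ as above and a short-range repulsive interaction. For $\varepsilon>0$ let $U(x)=V(\varepsilon x)-\mu$. Choose $\boldsymbol s$ to minimize $E_{\boldsymbol s}$ over all finite sequences of species, and let $\boldsymbol X^\varepsilon$ be the worldline ensemble of a ground state for $\boldsymbol s$. As $\varepsilon\to0$,*
$$\Bigl(\ell^{-1}\bigl(X_k^\varepsilon(\ell^2t)-R/\varepsilon\bigr)\Bigr)_{k\in\mathbb N,\,t\in\mathbb R}\xrightarrow{d}\boldsymbol{\mathcal A}.$$
*In particular, the rescaled rightmost particles converge to the Airy point process.*

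A minimizing $\boldsymbol s$ always exists; see Remark 4.3.

**Remark 2.5.** Condition (i) cannot be relaxed to $w=O(r^{-2})$. For fermions with $V=x^2$ and $w=\frac12\beta(\beta-2)r^{-2}$, $\beta>2$, the positions form a Gaussian $\beta$-ensemble, whose edge law is different [Sut71, RRV11]. Condition (ii) cannot be dropped either, since two non-interacting species of fermions give two independent Airy processes.

The next result prescribes the number of particles instead of the chemical potential.

**Theorem 2.6** (Fixed particle number). *Take one species, $U(x)=x^2$, and one of the following $N$-dependent interactions.*

- *(a) Lieb–Liniger bosons: $w=0$ and $g=g_N<\infty$, with $g_N/N^{1/8}\to\infty$.*
- *(b) Fermions with pair potential $Nw(\sqrt N\,r)$, where $w:(0,\infty)\to[0,\infty)$ is convex and $r^2w(r)\to0$ at infinity.*

*Let $E_M$ be the ground state energy of $M$ particles with this interaction. Put $\mu_N=E_N-E_{N-1}$ and $\ell_N=(2\sqrt{\mu_N})^{-1/3}$. Then the $N$-particle worldline ensembles satisfy*
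$$\Bigl(\ell_N^{-1}\bigl(X_k(\ell_N^2t)-\sqrt{\mu_N}\bigr)\Bigr)_{k\in\mathbb N,\,t\in\mathbb R}\xrightarrow{d}\boldsymbol{\mathcal A}.$$

**Remark 2.7.** For other interactions, we treat only the particle numbers selected by a chemical potential. We expect the exponent $1/8$ to be optimal but do not prove this. The spin chains also discussed in [Ste19] are not treated here.

## 3. Convergence of worldline ensembles

### 3.1. Assumptions

We work with a sequence of gases indexed by $n$, written in units adapted to the edge. The constant $\kappa\in(0,1)$ below does not depend on $n$.

**Assumption 1** (Equilibrium). The sequence $\boldsymbol s^n$ minimizes $E_{\boldsymbol s}$ for the $n$th trap and interaction, and $\boldsymbol X^n$ is the worldline ensemble of a ground state for $\boldsymbol s^n$.

**Assumption 2** (Linear edge). We have $U_n(y)\to y$ locally uniformly. Moreover, $U_n(y)\ge-\kappa^{-1}(1+|y|)$ for all $y$, and $U_n(y)\ge\kappa$ for $y\ge1$.

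**Assumption 3** (Short-range repulsion). There are positive $b_n\to0$ such that every pair $s,s'$ has either $g^n_{ss'}\ge\kappa/b_n$, or $w^n_{ss'}\ge\kappa/b_n^2$ on $(0,b_n]$. Moreover, with
$$D_n=\sup(U_n)_-,\qquad\theta_n(\delta)=\max_{s,s'}\,\sup_{r\ge\delta}r^2w^n_{ss'}(r),$$
we have $(1+b_n^2D_n)\theta_n(\delta)\to0$ for every $\delta>0$.

**Theorem 3.1.** *Under Assumptions 1–3, $\boldsymbol X^n\xrightarrow{d}\boldsymbol{\mathcal A}$.*

### 3.2. Ingredients for the proof

Assumptions 1–3 are in force in this subsection. The next three propositions are proved in Sections 5, 6 and 7, respectively.

**Proposition 3.2** (Tightness). *The number of particles tends to infinity, and $(\boldsymbol X^n)$ is tight. For each $a\in(0,1)$ there is $C_a$ such that, for all $K\ge1$,*
$$\limsup_n\mathbb P(X_1^n(0)\ge K)\le C_a\,e^{-\frac43(K-a)^{3/2}}.\tag{3.1}$$

**Proposition 3.3** (Uniform separation). *For all $k$ and $T$,*
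$$\lim_{\delta\to0}\limsup_n\mathbb P\Bigl(\min_{i\le k}\min_{|t|\le T}\bigl(X_i^n(t)-X_{i+1}^n(t)\bigr)\le\delta\Bigr)=0.$$

**Proposition 3.4.** *If $\boldsymbol X$ is a subsequential limit, then $(X_k(t)-t^2)_{k,t}$ has the Brownian Gibbs property.*

**Corollary 3.5.** *Every subsequential limit has the form $\boldsymbol{\mathcal A}+\mathfrak c$, where $\mathfrak c\le0$ is independent of $\boldsymbol{\mathcal A}$.*

*Proof.* The limit is stationary, so Proposition 2.2 applies. Suppose $p=\mathbb P(\mathfrak c\ge2a)>0$ for some $a\in(0,1)$. By (3.1),
$$p\,\mathbb P(\mathcal A_1(0)>K-2a)\le C_ae^{-\frac43(K-a)^{3/2}}.$$
This contradicts (2.1) for large $K$, since $(K-a)^{3/2}-(K-2a)^{3/2}\sim\frac32a\sqrt K$. ∎

The last two ingredients concern an extra path. Let $\boldsymbol f$ be an ordered family of curves, with $f_0=\infty$. Let $\phi\ge0$ be bounded with compact support. For $i\ge0$, define
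$$\Gamma_{T,i}(\boldsymbol f;\phi)=\int\phi(\gamma(0))\phi(\gamma(T))\,e^{-\int_0^T\gamma\,dt}\,\mathbf 1\{f_i>\gamma>f_{i+1}\text{ on }[0,T]\}\,\mathbb W(d\gamma),$$
and let $\Gamma_T=\sum_{i\ge0}\Gamma_{T,i}$. The following two bounds are proved in Section 8.

**Proposition 3.6.** *Every subsequential limit $\boldsymbol X$ satisfies $\mathbb E\,\Gamma_T(\boldsymbol X;\phi)\le\|\phi\|_2^2$ for all $T>0$.*

**Proposition 3.7.** *For all large $T$, $\mathbb E\,\Gamma_T(\boldsymbol{\mathcal A};\mathbf 1_{[0,1]})\ge cT^{-2}$.*

*Proof of Theorem 3.1.* It remains to show that $\mathfrak c\ge0$ in Corollary 3.5. Otherwise $p=\mathbb P(-K\le\mathfrak c\le-a)>0$ for some $K>a>0$. Translating the path $\gamma$ shows that, on this event,
$$\Gamma_T(\boldsymbol{\mathcal A}+\mathfrak c;\mathbf 1_{[-K,1]})=e^{-\mathfrak cT}\,\Gamma_T(\boldsymbol{\mathcal A};\mathbf 1_{[-K-\mathfrak c,1-\mathfrak c]})\ge e^{aT}\,\Gamma_T(\boldsymbol{\mathcal A};\mathbf 1_{[0,1]}).$$
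Independence and Propositions 3.6 and 3.7 give $K+1\ge cp\,e^{aT}T^{-2}$ for all large $T$, a contradiction. ∎

### 3.3. Verifying the assumptions

Substituting $x=x_0+\ell y$ and multiplying the Hamiltonian by $\ell^2$ replaces $(U,g,w)$ by
$$\bigl(\ell^2U(x_0+\ell\,\cdot),\ \ell g,\ \ell^2w(\ell\,\cdot)\bigr).$$
It rescales the worldlines exactly as in Theorems 2.4 and 2.6.

*Proof of Theorem 2.4.* Assumption 1 holds by the choice of $\boldsymbol s$. The rescaled trap is $\ell^2(V(R+\varepsilon\ell y)-\mu)$. It tends to $y$ locally uniformly, since $\varepsilon\ell\to0$ and $\varepsilon\ell^3V'(R)=1$. The hypotheses on $V$ give $V(R+z)-\mu\ge-C|z|$ for all $z$, and $V(R+z)-\mu\ge c\min(z,1)$ for $z>0$. Assumption 2 follows.

By (ii), the first part of Assumption 3 holds with $b=c/\ell$, for small enough $c$ and $\kappa$. Since $D\le C\ell^2$, the product $b^2D$ is bounded. Finally, (i) gives
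$$\theta(\delta)=\max_{s,s'}\sup_{r\ge\ell\delta}r^2w_{ss'}(r)\to0.$$
So Theorem 3.1 applies. ∎

For fixed particle number we need the following lemma, proved in Appendix A.

**Lemma 3.8.** *In both cases of Theorem 2.6, $2E_M\le E_{M-1}+E_{M+1}$ for all $M\ge1$.*

*Proof of Theorem 2.6.* By Lemma 3.8, $M=N$ minimizes $E_M-\mu_NM$. So Assumption 1 holds for the trap $x^2-\mu_N$, which rescales to $y+\ell_N^4y^2$. Assumption 2 then holds provided $\mu_N\to\infty$. Convexity also gives
$$E_M/M\le\mu_N\le E_{2N}/N\qquad(1\le M\le N).\tag{3.2}$$

*Case (a).* Fix $M$. As $g_N\to\infty$, monotone convergence of forms and the compact embedding show that $E_M$ tends to the free fermion energy $M^2$. Hence $\mu_N\to\infty$.

A product of Gaussians of width $\sigma=(g_NN)^{1/3}$ shows that
$$E_{2N}\le C\bigl(N\sigma^{-2}+N\sigma^2+g_NN^2/\sigma\bigr)\le CN(g_NN)^{2/3}.$$
Therefore $g_N\ell_N\ge c(g_N^8/N)^{1/9}\to\infty$. Assumption 3 holds with $b=1/(g_N\ell_N)$ and $\theta=0$.

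*Case (b).* Here $E_N\ge N^2$. Choose $K$ with $w(r)\le r^{-2}$ for $r\ge K$. Place $2N$ particles in consecutive intervals of length $N^{-1/2}$, separated by gaps $KN^{-1/2}$. This shows that $E_{2N}\le CN^2$.

Hence $\mu_N\asymp N$ by (3.2), so $\ell_N\sqrt N\to\infty$ and $\theta(\delta)\to0$. Since $g=\infty$, we may take $b\to0$ so fast that $b^2D\le1$. ∎

## 4. Density estimates

In Sections 4–8 we often drop the index $n$, and we take $n$ so large that $b\le1$. We write $Q,E,\psi$ for the objects attached to $\boldsymbol s^n$. The expectation of a function of $\boldsymbol x$ refers to $\psi^2d\boldsymbol x$, and $\rho(I)=\mathbb E\,\#\{i:x_i\in I\}$.

### 4.1. Removing a particle

For $f$ in the form domain and bounded Lipschitz $G$, the product rule gives
$$Q(Gf)=Q(f,G^2f)+\int|\nabla G|^2f^2.\tag{4.1}$$
Taking $f=\psi$ and using the eigenvalue equation, we get
$$Q(G\psi)=E\,\mathbb E[G^2]+\mathbb E|\nabla G|^2.\tag{4.2}$$

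Let $\hat{\boldsymbol x}_i$ denote $\boldsymbol x$ without its $i$th entry. Given $\hat{\boldsymbol x}_i$, an interval $J$ and $\varphi\in H^1(\mathbb R)$, set
$$e_i(\varphi;J)=\int_J\Bigl(\varphi'(y)^2+\sum_{j\ne i}W_{s_is_j}(y-x_j)\varphi(y)^2\Bigr)dy.$$
For bounded Lipschitz $\zeta:\mathbb R\to\mathbb R$, let $\varphi_i$ be $\zeta(x_i)\psi(\boldsymbol x)$, regarded as a function of $x_i$. Put
$$\mathcal K(\zeta)=\sum_i\int e_i(\varphi_i;\mathbb R)\,d\hat{\boldsymbol x}_i.$$

**Lemma 4.1.** *We have $\;0\le\mathcal K(\zeta)\le\int(\zeta'^2-U\zeta^2)\,d\rho$.*

*Proof.* Let $f=\zeta(x_i)\psi$. Separating the terms that involve particle $i$ gives
$$Q(f)=\int e_i(\varphi_i;\mathbb R)\,d\hat{\boldsymbol x}_i+\mathbb E[U(x_i)\zeta(x_i)^2]+\int Q_{\hat{\boldsymbol s}_i}\bigl(f(x_i,\cdot)\bigr)\,dx_i.$$
By Assumption 1, the last term is at least $E\|f\|_2^2$. By (4.2), the left side equals $E\|f\|_2^2+\mathbb E[\zeta'(x_i)^2]$. Subtract and sum over $i$. ∎

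### 4.2. Local exclusion

**Lemma 4.2.** *There is $C_0=C_0(\kappa)\ge1$ with the following property. If an interval $J$ of length $l$ contains at least $p\ge1$ of the points $x_j$, $j\ne i$, then*
$$\int_J\varphi^2\le C_0\Bigl(l^2+\frac{b(l+b)}p\Bigr)e_i(\varphi;J).$$

*Proof.* For every $z\in J$, Cauchy–Schwarz gives
$$\int_J\varphi^2\le2l\varphi(z)^2+2l^2\int_J\varphi'^2.$$
Let $x_j\in J$. If $g_{s_is_j}\ge\kappa/b$, take $z=x_j$. Otherwise average $z$ over $J\cap[x_j-b,x_j+b]$, which has length at least $\min(l,b)$. In either case Assumption 3 gives
$$\int_J\varphi^2\le2l^2\int_J\varphi'^2+\frac{2b(l+b)}\kappa\int_JW_{s_is_j}(y-x_j)\varphi(y)^2\,dy.$$
Now average over the indices $j$ with $x_j\in J$. ∎

**Remark 4.3.** Lemma 4.2 does not use Assumption 1, and it shows that a minimizing $\boldsymbol s$ exists. Cover $\{U\le1\}$ by finitely many disjoint short boxes. Choose $p$ so that $\frac12e_i(\varphi;J)\ge(1+D)\int_J\varphi^2$ whenever the box $J$ holds at least $p$ other particles. All but boundedly many particles then contribute at least $1$ to the energy. Hence $E_{\boldsymbol s}\ge N-C$, with $C$ independent of $\boldsymbol s$.

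**Proposition 4.4.** *There is $C=C(\kappa)$ such that $\mathcal K(e^{-|\cdot|})\le C$ and, for all $m\in\mathbb Z$,*
$$\rho([m,m+1))\le C(1+|m|)^{1/2}\bigl(1+b^2\min\{1+|m|,D\}\bigr).$$

*Proof.* Put $I_m=[m,m+1)$ and $\alpha_m=\min\{3\kappa^{-1}(1+|m|),\,1+D\}$. Then $1-U\le\alpha_m$ on $I_m$, and
$$1\le\alpha_m\le(1+|m-m_0|)\,\alpha_{m_0}\qquad\text{for all }m,m_0.\tag{4.3}$$

Cut $I_m$ into boxes of length $l=1/\lceil2\sqrt{C_0\alpha_m}\rceil$, and let $p_m=\lceil4C_0\alpha_mb(l+b)\rceil$. Call a particle in $I_m$ *crowded* if its box holds at least $p_m$ other particles. For such a box $J$, Lemma 4.2 gives
$$e_i(\varphi;J)\ge2\alpha_m\int_J\varphi^2.\tag{4.4}$$
Each box holds at most $p_m\le C(1+b^2\alpha_m)$ particles that are not crowded. So $I_m$ holds at most $Cu_m$ of them, where $u_m=\alpha_m^{1/2}(1+b^2\alpha_m)$.

Fix $m_0$ and take $\zeta(y)=e^{-|y-m_0|}$. Let $\Sigma=\mathbb E\sum_i\alpha_{\lfloor x_i\rfloor}\zeta(x_i)^2$, which is finite. Lemma 4.1 gives $\mathcal K(\zeta)\le\Sigma$. On the other hand, (4.4) and (4.3) give
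$$\mathcal K(\zeta)\ge2\Sigma-C\sum_m\alpha_mu_me^{-2|m-m_0|}\ge2\Sigma-C\alpha_{m_0}u_{m_0}.$$
Hence $\mathcal K(\zeta)\le\Sigma\le C\alpha_{m_0}u_{m_0}$. The first claim is the case $m_0=0$. The second follows from $\Sigma\ge e^{-2}\alpha_{m_0}\rho(I_{m_0})$. ∎

It follows that a point near the edge hardly feels the particles at positive distance from it.

**Corollary 4.5.** *Fix $\delta,L>0$. There are functions $\mathcal I_n(\boldsymbol x)\ge0$ with $\mathbb E\,\mathcal I_n\to0$ such that, for all $|y|\le L$ and $s\in\mathsf S$,*
$$\sum_{j:\,|x_j-y|\ge\delta}w_{ss_j}(|y-x_j|)\le\mathcal I_n(\boldsymbol x).$$

*Proof.* Take $\mathcal I_n=C_{\delta,L}\,\theta_n(\delta)\sum_j(1+x_j^2)^{-1}$. By Proposition 4.4,
$$\mathbb E\,\mathcal I_n\le C_{\delta,L}\,\theta_n(\delta)(1+b_n^2D_n)\sum_m(1+|m|)^{-3/2}.$$
This tends to $0$ by Assumption 3. ∎

## 5. Tail estimates and tightness

We prove Proposition 3.2 from three lemmas. The first is an Agmon-type estimate [Agm82].

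**Lemma 5.1** (Upper tail). *For $a\in(0,1)$ and $K\ge1$,*
$$\limsup_n\rho([K,\infty))\le C_ae^{-\frac43(K-a)^{3/2}}.$$

*Proof.* Let $\zeta(y)=y_+$ for $y\le1$, and let
$$\zeta(y)=\exp\int_1^{\min(y,K)}\sqrt{z-a}\,dz\qquad\text{for }y\ge1.$$
By Assumption 2, for large $n$ the function $U\zeta^2-\zeta'^2$ is at least $-2$ on $[0,1]$. It is at least $\min(a/2,\kappa)\zeta^2$ on $[1,\infty)$. Lemma 4.1 and Proposition 4.4 therefore give
$$\min(a/2,\kappa)\,\zeta(K)^2\rho([K,\infty))\le2\rho([0,1])\le C.$$
Finally, $\zeta(K)^2\ge c\,e^{\frac43(K-a)^{3/2}}$. ∎

**Lemma 5.2** (Empty intervals). *For $y<-4$,*
$$\limsup_n\mathbb P\bigl(\text{no particle lies in }(y-3,y+3)\bigr)\le\frac1{|y|-4}.$$

*Proof.* Let $f(z)=\cos(\frac\pi2(z-y))\mathbf 1_{|z-y|\le1}$. Then $\int f^2=1$ and $\int f'^2<3$. Let
$$G(\boldsymbol x)=\min\Bigl\{1,\bigl(\min_j|x_j-y|-2\bigr)_+\Bigr\}.$$
Then $|\nabla G|\le1$, and $G=1$ on the event in question.

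Add a particle of any species, and use $f\otimes G\psi$ as a trial function. On its support the new particle is at distance at least $1$ from all the others. Assumption 1, (4.2) and Corollary 4.5 give
$$E\,\mathbb E[G^2]\le E\,\mathbb E[G^2]+1+\Bigl(3+\max_{|z-y|\le1}U(z)\Bigr)\mathbb E[G^2]+\mathbb E\,\mathcal I_n.$$
The factor in parentheses tends to $4-|y|$. Hence $\limsup_n\mathbb E[G^2]\le1/(|y|-4)$. ∎

**Lemma 5.3** (Increments). *For all $k$, $t>0$ and $\lambda\in\mathbb R$, we have $\mathbb E\,e^{\lambda(X_k(t)-X_k(0))}\le e^{\lambda^2t}$.*

*Proof.* We use Davies' method [Dav89]. Let $F$ be bounded and $1$-Lipschitz, and put $f_t=e^{-t(H-E)}(e^{\lambda F}\psi)$. By (4.1) and $Q\ge E$,
$$\frac d{dt}\|e^{-\lambda F}f_t\|_2^2=-2(Q-E)(f_t,e^{-2\lambda F}f_t)\le2\lambda^2\|e^{-\lambda F}f_t\|_2^2.$$
Therefore
$$\mathbb E\,e^{\lambda(F(\boldsymbol B(t))-F(\boldsymbol B(0)))}=\langle\psi,e^{-\lambda F}f_t\rangle\le e^{\lambda^2t}.$$
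The $k$th largest coordinate is a $1$-Lipschitz function. Apply the bound to its truncations and use Fatou's lemma. ∎

*Proof of Proposition 3.2.* Lemma 5.1 gives (3.1). Now fix $k$ and $L>1$. If fewer than $k$ particles lie above $-L-6k$, then one of the intervals $(-L-6j,-L-6j+6)$, $1\le j\le k$, is empty. By Lemma 5.2, the limit superior of the probability of this is at most $k/(L-1)$.

Thus there are at least $k$ particles for large $n$, and $X_k^n(0)$ is tight. Lemma 5.3 gives $\mathbb E|X_k(t)-X_k(t')|^4\le C|t-t'|^2$, so Kolmogorov's criterion gives tightness of the curves. ∎

## 6. Uniform separation of curves

Let $d_i=\min_{j\ne i}|x_i-x_j|$. We first treat a single time.

**Lemma 6.1** (One-time separation). *For $L>0$ and $b\le r\le1$,*
$$\mathbb E\,\#\{i:|x_i|\le L,\ d_i\le r\}\le C_Lr^2.$$

*Proof.* Fix $\hat{\boldsymbol x}_i$, and let $J_m=[(m-1)r,(m+2)r]$. If $x_i\in[mr,(m+1)r)$ and $d_i\le r$, then $J_m$ contains another particle. Apply Lemma 4.2 with $p=1$ to each such $J_m$. No point lies in more than four of these intervals, so
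$$\int\varphi(x_i)^2\mathbf 1_{d_i\le r}\,dx_i\le Cr^2e_i(\varphi;\mathbb R).$$
Take $\varphi=e^{-|x_i|}\psi$, integrate over $\hat{\boldsymbol x}_i$ and sum over $i$. The right side becomes $Cr^2\mathcal K(e^{-|\cdot|})$, which is at most $Cr^2$ by Proposition 4.4. ∎

To pass to all times we use the maximal inequality of Kipnis–Varadhan [KV86, Lemma 1.12]. For a stationary reversible Markov process with continuous paths and Dirichlet form $\mathcal E$, and for continuous $F$ in the domain of $\mathcal E$,
$$\mathbb P\Bigl(\sup_{|t|\le T}|F(\boldsymbol B(t))|\ge1\Bigr)\le C\bigl(\mathbb E[F^2]+T\mathcal E(F)\bigr)^{1/2},\tag{6.1}$$
with $C$ absolute. For the worldline process and bounded Lipschitz $F$, identity (4.2) says that $\mathcal E(F)=\mathbb E|\nabla F|^2$.

*Proof of Proposition 3.3.* Fix $L>0$ and $\delta<1/2$, and take $n$ so large that $b\le\delta$. Let $\chi:\mathbb R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[-L,L]$, and supported in $[-L-1,L+1]$. With $\lambda=\log(1/\delta)$, put
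$$\eta(r)=\min\bigl\{1,\lambda^{-1}(\log(1/r))_+\bigr\},\qquad F(\boldsymbol x)=\max_i\chi(x_i)\eta(d_i).$$
Since $|\nabla d_i|\le\sqrt2$, almost everywhere
$$F^2+|\nabla F|^2\le4\sum_i\mathbf 1_{|x_i|\le L+1}\bigl(\eta(d_i)^2+\eta'(d_i)^2\bigr).$$

We bound the expectation using Lemma 6.1. The terms with $d_i\le\delta$ contribute at most $C_L\delta^2$. On $(2^{-j-1},2^{-j}]\cap(\delta,1]$ we have $\eta^2+\eta'^2\le C4^j\lambda^{-2}$, so this range contributes at most $C_L\lambda^{-2}$. There are at most $C\lambda$ such ranges. Hence
$$\mathbb E[F^2+|\nabla F|^2]\le C_L/\lambda.$$

If a particle in $[-L,L]$ is within $\delta$ of another, then $F=1$. By (6.1), this happens at some time in $[-T,T]$ with probability at most $C_{L,T}\lambda^{-1/2}$. By tightness, the top $k$ curves stay in $[-L,L]$ during $[-T,T]$ with probability close to $1$ when $L$ is large. Let $n\to\infty$, then $\delta\to0$, then $L\to\infty$. ∎

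## 7. Brownian Gibbs property in the limit

*Proof of Proposition 3.4.* By Proposition 3.3, the limit $\boldsymbol X$ is strictly ordered. It suffices to treat $j=1$ in Definition 2.1, since the other cases follow by conditioning further.

Fix $k$ and $u<v$. For any ensemble, a prime denotes the result of replacing its top $k$ curves on $[u,v]$ by independent Brownian bridges with the same endpoints. Define
$$\mathsf O=\{\boldsymbol f:f_1>\dots>f_{k+1}\text{ on }[u,v]\},\qquad\Lambda(\boldsymbol f)=\exp\Bigl(-\sum_{i\le k}\int_u^vf_i\,dt\Bigr).$$
Let $\mathsf O_{\delta,L}$ be the set where $f_i-f_{i+1}\ge\delta$ and $|f_i|\le L$ on $[u,v]$ for all $i\le k$. We claim that
$$\mathbb E[\Phi(\boldsymbol X,\boldsymbol X')\Lambda(\boldsymbol X')]=\mathbb E[\Phi(\boldsymbol X',\boldsymbol X)\Lambda(\boldsymbol X')]\tag{7.1}$$
for every bounded continuous $\Phi$ that vanishes off $\mathsf O_{\delta,L}\times\mathsf O_{\delta,L}$.

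**The identity before the limit.** Let $\pi$ be an ordered list of $k$ distinct labels. Obtain $\boldsymbol B^\pi$ from $\boldsymbol B$ by replacing the paths with these labels by independent bridges on $[u,v]$. Let $\Lambda^\pi=e^{-A^\pi}$, where $A^\pi$ collects the terms of $A_{u,v}$ that involve these labels.

By (2.2), the conditional law of these $k$ paths given everything else is the bridge law tilted by $\Lambda^\pi$. The pair $(\boldsymbol B,\boldsymbol B^\pi)$ is therefore exchangeable under the measure $\Lambda^\pi(\boldsymbol B^\pi)\,d\mathbb P$.

Restrict to the symmetric event that, in both systems and throughout $[u,v]$, the paths labelled by $\pi$ are strictly the top $k$, in that order. On $\{\boldsymbol X^n\in\mathsf O\}$, continuity of the paths shows that exactly one list $\pi$ has this property for $\boldsymbol B$. Summing over $\pi$ gives (7.1) for $\boldsymbol X^n$, with $\Lambda(\boldsymbol X')$ replaced by
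$$\Lambda_n=\exp\Bigl(-\sum_{i\le k}\int_u^vU_n\bigl((X_i^n)'\bigr)\,dt-\mathcal J_n\Bigr).$$
Here $\mathcal J_n\ge0$ is the part of the interaction that involves the new bridges.

**Passing to the limit.** Where $\Phi\ne0$, each new bridge stays in $[-L,L]$ and at distance at least $\delta$ from every other path. The local times then vanish, and Corollary 4.5 gives
$$\mathcal J_n\le k\int_u^v\mathcal I_n(\boldsymbol B(t))\,dt+k^2(v-u)\delta^{-2}\theta_n(\delta).$$
By stationarity, the right side tends to $0$ in $L^1$. Also $U_n(y)\to y$ uniformly on $[-L,L]$. So replacing $\Lambda_n$ by $\Lambda((\boldsymbol X^n)')$ changes both sides by $o(1)$. The resulting integrands are bounded and continuous, so weak convergence gives (7.1).

**Conclusion.** Choose continuous cutoffs increasing to $\mathbf 1_{\mathsf O}$, each vanishing off some $\mathsf O_{\delta,L}$. Monotone convergence then extends (7.1) to all measurable $\Phi\ge0$ that vanish off $\mathsf O\times\mathsf O$.

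Let $\mathcal F$ be generated by the values of $\boldsymbol X$ outside $\{1,\dots,k\}\times(u,v)$. These values are shared by $\boldsymbol X'$. Put
$$Z=\mathbb E[\Lambda(\boldsymbol X')\mathbf 1_{\mathsf O}(\boldsymbol X')\mid\mathcal F].$$
Since $\boldsymbol X\in\mathsf O$ almost surely, we have $0<Z<\infty$. For $F\ge0$ and $\mathcal F$-measurable $G\ge0$, take
$$\Phi(\boldsymbol f,\boldsymbol f')=F(\boldsymbol f)\,GZ^{-1}\,\mathbf 1_{\mathsf O}(\boldsymbol f)\mathbf 1_{\mathsf O}(\boldsymbol f').$$
Then (7.1) yields
$$\mathbb E[F(\boldsymbol X)\mid\mathcal F]=Z^{-1}\,\mathbb E[F(\boldsymbol X')\Lambda(\boldsymbol X')\mathbf 1_{\mathsf O}(\boldsymbol X')\mid\mathcal F].$$

By the Cameron–Martin theorem, tilting a Brownian bridge by $e^{-\int_u^v\gamma\,dt}$ adds the function $(t-u)(t-v)$ to it. After subtracting $t^2$, the top $k$ curves are thus Brownian bridges conditioned to avoid each other and the next curve. ∎

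## 8. Adding a worldline

### 8.1. The upper bound

*Proof of Proposition 3.6.* Add a particle of any species $s$, and let $H^+$ be the resulting operator. Assumption 1 gives $H^+\ge E$. By the Feynman–Kac formula,
$$\|\phi\|_2^2\ge\bigl\langle\phi\otimes\psi,\,e^{-T(H^+-E)}\phi\otimes\psi\bigr\rangle=\mathbb E\int\phi(\gamma(0))\phi(\gamma(T))\,e^{-\int_0^T(U_n(\gamma)+\sum_jW_{ss_j}(\gamma-B_j))\,dt}\,\mathbb W(d\gamma).$$

Fix $k,L,\delta$. Keep only the paths $\gamma$ that satisfy $|\gamma|<L$ and $X_i^n-\delta>\gamma>X_{i+1}^n+\delta$ on $[0,T]$, for some $0\le i\le k$. By Corollary 4.5, the interaction of such a path is at most $\int_0^T\mathcal I_n(\boldsymbol B(t))\,dt$, which tends to $0$ in $L^1$. Also $U_n(\gamma)\to\gamma$ uniformly over these paths.

Up to $o(1)$, what remains is the expectation of a bounded lower semicontinuous function of $\boldsymbol X^n$. The bound $\|\phi\|_2^2$ therefore passes to $\boldsymbol X$. Let $k,L\to\infty$ and $\delta\to0$, using monotone convergence. ∎

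### 8.2. The lower bound for the Airy line ensemble

*Proof of Proposition 3.7.* We approximate $\boldsymbol{\mathcal A}$ by free fermions in the trap $x^2-2n$. The minimizing particle number is $n$, and the rescaled trap is $U_n(y)=y+\ell^4y^2$ with $\ell=2^{-1/2}n^{-1/6}$. Assumptions 1–3 hold.

By Corollary 3.5, any subsequential limit is $\boldsymbol{\mathcal A}+\mathfrak c$ with $\mathfrak c\le0$. The positions are GUE eigenvalues, so $\mathcal A_1(0)+\mathfrak c$ has the law of $\mathcal A_1(0)$ [TW94]. Hence $\mathfrak c=0$, and $\boldsymbol X^n\xrightarrow{d}\boldsymbol{\mathcal A}$ for this gas.

**A determinant.** Let $h_n=-\partial^2+U_n$, and let $\varphi_1,\dots,\varphi_n$ be its orthonormal eigenfunctions with negative eigenvalues. Choose signs so that $\Omega=\det[\varphi_j(x_i)]$ is positive on $\{x_1>\dots>x_n\}$.

Put $\phi=\mathbf 1_{[0,1]}$. On the chamber $\{x_0>\dots>x_n\}$, let $\Psi$ be the determinant built from $\phi,\varphi_1,\dots,\varphi_n$. Expanding along its first column gives
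$$\Psi=\sum_{i=0}^n(-1)^i\Psi_i,\qquad\Psi_i(\boldsymbol x)=\phi(x_i)\,\Omega(\hat{\boldsymbol x}_i).$$

Let $S=e^{-\frac T2(H^+-E)}$, where $H^+$ is the $(n+1)$-particle Dirichlet operator on this chamber. Then $\|S\|\le1$. The determinant $\Psi$ is unchanged if $\phi$ is replaced by $\mathbf 1_{h_n>0}\,\phi$, and the semigroup acts on each column separately. Hence
$$\langle\phi,e^{-Th_n}\mathbf 1_{h_n>0}\,\phi\rangle^{1/2}=\|S\Psi\|\le\sum_{i=0}^n\|S\Psi_i\|.\tag{8.1}$$

**The left side of (8.1).** The operators $h_n$ converge to $h=-\partial^2+y$ on the core $C_c^\infty$, and so in the strong resolvent sense. The spectral measure of $\phi$ for $h$ is $\langle\phi,\operatorname{Ai}(\cdot-\lambda)\rangle^2d\lambda$, and $\operatorname{Ai}>0$ on $[-1,1]$. So for $T\ge1$,
$$\liminf_n\,\langle\phi,e^{-Th_n}\mathbf 1_{h_n>0}\,\phi\rangle\ge\int_0^1e^{-T\lambda}\langle\phi,\operatorname{Ai}(\cdot-\lambda)\rangle^2d\lambda\ge c/T.$$

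**The right side of (8.1).** By the Feynman–Kac formula and the inequality $U_n(y)\ge y$,
$$\|S\Psi_i\|^2\le\mathbb E\,\Gamma_{T,i}(\boldsymbol X^n;\phi)\qquad(i<n).$$
The functional $\Gamma_{T,i}(\cdot;\phi)$ is bounded and continuous. Indeed, given the increments of $\gamma$, at most two starting points make it touch a given curve without crossing it. So the right side converges to $q_i=\mathbb E\,\Gamma_{T,i}(\boldsymbol{\mathcal A};\phi)$.

We also need a bound that is summable in $i$, uniformly in $n$. Hadamard's inequality for the determinantal correlation functions, with Proposition 4.4 and Lemma 5.1, gives
$$\|S\Psi_i\|^2\le\|\Psi_i\|^2\le\mathbb P(\text{at least }i\text{ particles lie in }[0,\infty))\le\frac{\rho([0,\infty))^i}{i!}\le\frac{C^i}{i!}.$$

Letting $n\to\infty$ in (8.1) now yields
$$cT^{-1/2}\le\sum_{i\le T}q_i^{1/2}+\sum_{i>T}(C^i/i!)^{1/2}.$$
The last sum is $o(T^{-1/2})$. By Cauchy–Schwarz, $\sum_iq_i\ge cT^{-2}$ for large $T$. ∎

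## Appendix A. Convexity of the ground state energy

*Proof of Lemma 3.8, case (a).* We rotate two copies of the gas into a basis where a Perron–Frobenius argument applies. A similar rotation is used for spin chains in [AL86].

Let $e_1,e_2$ be the standard basis of $\mathbb C^2$, and put $e_\pm=(e_1\pm\mathrm ie_2)/\sqrt2$. Consider functions $\Psi:\mathbb R^{2M}\to(\mathbb C^2)^{\otimes2M}$ that are invariant under simultaneous permutations of coordinates and tensor factors. Give them the energy
$$\int\Bigl(|\nabla\Psi|^2+|\boldsymbol x|^2|\Psi|^2+2g\sum_{i<j}\delta(x_i-x_j)|P_{ij}\Psi|^2\Bigr)d\boldsymbol x,$$
where $P_{ij}$ projects the factors $i,j$ onto the span of $e_+\otimes e_+$ and $e_-\otimes e_-$.

The number $m$ of factors $e_+$ is conserved, and the lowest energy in sector $m$ is $E_m+E_{2M-m}$. It suffices to find a global minimizer in sector $M$.

Suppose a minimizer lies in a sector $m\ne M$. Applying $e_2\mapsto-e_2$ in every factor preserves the energy and maps sector $m$ to sector $2M-m$. Adding the minimizer to its image gives a nonzero minimizer $\Psi$. In the basis $e_1,e_2$, its components vanish whenever the index $2$ occurs an odd number of times.

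On $\{x_i=x_j\}$, these components are symmetric in their $i$th and $j$th indices. Displaying only those two indices and summing over the others, we have there
$$|P_{ij}\Psi|^2=\sum\bigl(\tfrac12|\Psi_{11}-\Psi_{22}|^2+2|\Psi_{12}|^2\bigr).$$
Replacing every component by its modulus increases neither this term nor the kinetic energy. So it produces another minimizer $\widetilde\Psi$.

Let $\xi$ be the symmetrization of $e_+^{\otimes M}\otimes e_-^{\otimes M}$. Up to a positive factor, $\xi$ is the symmetric tensor of the polynomial $(z_1^2+z_2^2)^M$. Its components with an even number of indices $2$ are therefore positive.

It follows that $\langle\xi,\widetilde\Psi(\boldsymbol x)\rangle>0$ wherever $\widetilde\Psi(\boldsymbol x)\ne0$. Since $\xi$ lies in sector $M$, the projection of $\widetilde\Psi$ onto that sector is a nonzero minimizer. ∎

*Proof of Lemma 3.8, case (b).* Set
$$Z_M(T)=\int e^{-|\boldsymbol B(0)|^2-|\boldsymbol B(T)|^2-A_{0,T}(\boldsymbol B)}\,\mathbf 1\{B_1>\dots>B_M\text{ on }[0,T]\}\,d\mathbb W^{\otimes M}.$$
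By the spectral theorem, $T^{-1}\log Z_M(T)\to-E_M$. It is therefore enough to show that $Z_{M+1}Z_{M-1}\le Z_M^2$.

Impose the ordering only on a dyadic time grid of mesh $\tau$, and replace the integrals of the trap and of the pair potential $w$ by Riemann sums. Paths that touch without crossing form a null set. By dominated convergence, it suffices to prove the inequality for these discretized integrals.

The discretized density of $M-1$ paths is a product of functions of one variable and log-concave functions of differences of two variables. The latter are the Gaussian steps and the factors $\mathbf 1_{r>0}e^{-\tau w(r)}$. Such a density is log-supermodular, so it satisfies the FKG inequality [KR80].

In $Z_{M+1}$, fix the top and bottom paths, and bound the factors between these two by $1$. Since $w$ is nonincreasing, the factors joining the top path to the middle $M-1$ paths form a decreasing function of those paths. The factors joining the bottom path to them form an increasing function. Applying FKG and then integrating over the two outer paths gives
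$$Z_{M+1}/Z_{M-1}\le(Z_M/Z_{M-1})^2.\qquad∎$$
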